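\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\ess}{ess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pc}{Pc}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}

\title{Measure equivalence rigidity of almost all Kac-Moody lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

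\begin{document}
\maketitle

\begin{abstract}
For almost every $2$-spherical diagram and every large finite field, we determine the measure equivalence class of the corresponding simple Kac-Moody lattice: up to finite kernels, it consists of the lattices acting on the same product of buildings. Two of these finitely presented, Kazhdan, simple groups are measure equivalent only if their buildings are isomorphic. The proof follows commuting parabolic subgroups through a coupling.

\vspace*{2mm}\noindent 2020 Mathematics Subject Classification: 20E32, 20E42, 20F55, 20G44, 22D40, 37A20.

\vspace*{2mm}\noindent Keywords and Phrases: Infinite simple groups, Kac-Moody groups, measure equivalence, rigidity, buildings, Coxeter groups.
\end{abstract}

\section{Introduction}

Kac-Moody lattices provide infinite groups that are at once finitely presented, Kazhdan and simple \cite{AM,DJ,CR}. Such a lattice is built from a generalized Cartan matrix and a finite field $\mathbb F_q$, and it acts on a product $X_+\times X_-$ of two isomorphic buildings. L\'opez Neumann \cite{LN} proved that these groups fall into infinitely many measure equivalence classes. His theorem leaves two questions open. When are two of these groups measure equivalent? Which other groups belong to their classes?

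We answer both questions for the following diagrams.

\begin{defn}\label{generic}
A $2$-spherical Coxeter system $(W,S)$ is \textit{generic} if, for all disjoint $I,I'\subseteq S$ with $|I|+|I'|\leq 40$, some generator outside $I\cup I'$ commutes with every element of $I$ and with no element of $I'$.
\end{defn}

The proportion of generic diagrams among those of rank $n$ tends to $1$, and there are explicit examples (Section 6). Below, $q_0(n)$ is a bound on the field ensuring property (T) in rank at most $n$, and isomorphisms of buildings are allowed to permute types.

\begin{thm}\label{rigidity}
Let $\Lambda$ be a simple Kac-Moody lattice over $\mathbb F_q$ whose Weyl group is generic of rank $n$, with $q\geq q_0(n)$. A countable group $\Gamma$ is measure equivalent to $\Lambda$ if and only if there is a homomorphism $\Gamma\to\Aut(X_+\times X_-)$ with finite kernel whose image is a lattice.
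\end{thm}

\begin{thm}\label{classification}
Two lattices as in Theorem \ref{rigidity} are measure equivalent if and only if their buildings are isomorphic. In particular, they then have the same field and the same Coxeter diagram. If the diagrams are simply laced, the lattices are measure equivalent if and only if they are isomorphic.
\end{thm}

No integrability is assumed of the measure equivalence. The earlier results on measure equivalence of Kac-Moody lattices that we know of \cite{Pe,LN} rest on Gaboriau's theorem that $\ell^2$-Betti numbers are invariant up to proportionality \cite{Ga}. The same invariant separates uncountably many finitely generated groups in \cite{FS}. It is far from sufficient here: we obtain $2^{(1/2-o(1))n^2}$ pairwise non measure equivalent lattices of rank $n$, over the same field, with proportional $\ell^2$-Betti numbers (Corollary \ref{betti}).

Theorem \ref{rigidity} is the analogue of Furman's theorem for higher rank lattices \cite{Fu}. Statements of this kind were also proved by Kida for mapping class groups \cite{Ki} and by Guirardel and Horbez for $\mathrm{Out}(F_N)$ \cite{GH}. Their method is to show that a coupling preserves a combinatorial object, such as the curve complex, and then to compute the automorphisms of this object. It was adapted to right-angled Artin groups and graph products in \cite{HH,EH}, and we follow the same plan. Unlike those last groups, ours are Kazhdan, and their buildings contain Euclidean buildings of higher rank.

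The proof has three steps. First, in an irreducible building that is neither spherical nor affine, we show that the points at infinity lying in no proper residue behave like the boundary of a hyperbolic space. This uses the Grid Lemma of Caprace and Marquis \cite{CM}, and retractions in the manner of Caprace and Fujiwara \cite{CF}. Second, we attach to each parabolic subgroup on one side of a coupling a \textit{support} on the other side, and show that commuting subgroups have orthogonal supports, once affine components are discarded. The barycenter argument used there goes back to Zimmer and Adams \cite{Zi,Ad}, and the Weyl group argument is due to Bader and Furman \cite{BF}. They were combined for cocycles in \cite{GHL}; see \cite{MS} for the first results on products. Third, we reconstruct a generic building from this orthogonality relation.

The first two steps apply to every $2$-spherical diagram (Theorem \ref{sigma}). The third does not. In particular we do not classify the lattices with sparse diagrams, such as $E_n$ or the examples of \cite{LN}.

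The paper is organized as follows.

Section 2 gathers what we need about residues, Kac-Moody groups and couplings.

Section 3 studies points at infinity and constructs the barycenter map.

Section 4 applies it to cocycles, and then to supports in a coupling.

Section 5 reconstructs generic buildings and proves Theorems \ref{rigidity} and \ref{classification}.

Section 6 gives examples and compares our result with $\ell^2$-Betti numbers.

\tableofcontents

\section{Buildings, Kac-Moody groups and couplings}

Buildings are thick, locally finite and of finite rank. We identify a building with its set of chambers and denote by $d$ the gallery distance. Our reference is \cite{AB}.

\subsection{Residues and parallel classes}

Let $X$ be a building of type $(W,S)$. We view subsets $J\subseteq S$ as subdiagrams. A connected subset is spherical, affine, or \textit{indefinite} (neither of the two). In general, $J$ is \textit{essential} if none of its components is spherical, and \textit{indefinite} if all of them are indefinite. Let $J^{\ess}$ and $J^{\ind}$ be the unions of the non-spherical and of the indefinite components of $J$. Let $J^\perp$ be the set of generators outside $J$ that commute with $J$.

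We use the following standard facts.

1. Every residue $R$ has a projection, with $d(x,y)=d(x,\proj_R x)+d(\proj_R x,y)$ for $y\in R$. Consequently, finitely many pairwise intersecting residues have a common chamber. We call this the \textit{Helly property}.

2. For residues $R,R'$, the sets $\proj_R R'$ and $\proj_{R'}R$ are residues. In an apartment meeting both, they have the same stabilizer in the Weyl group \cite[Chapter 21]{MPW}.

3. If $J$ is essential and $wW_Jw^{-1}=W_{J'}$, then $J'=J$ and $w\in W_{J\cup J^\perp}$. A proper standard parabolic subgroup of an infinite irreducible Coxeter group has infinite index \cite{De}.

\begin{defn}
Let $J$ be essential and $c\in X$. The \textit{class} $Q=[J,c]$ is the pair formed by $J$ and the residue $\Pi(Q)$ of type $J\cup J^\perp$ containing $c$. We call $J$ its \textit{type}, $\rk Q=|J|$ its \textit{rank} and $\Pi(Q)$ its \textit{region}.

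We write $Q_1\leq Q_2$ if $Q_i=[J_i,c]$ for a common chamber $c$, with $J_1\subseteq J_2$. We write $Q_1\perp Q_2$ if the same holds with $J_1\subseteq J_2^\perp$, and then put $Q_1\times Q_2=[J_1\cup J_2,c]$.
\end{defn}

Thus $Q$ stands for the family of parallel $J$-residues in $\Pi(Q)$. A class is called connected, affine or indefinite when its type is, and its components and its indefinite part $Q^{\ind}$ are defined through its type. There is one class $\emptyset$ of empty type, which counts as indefinite but not as connected. A residue $R$ of type $J$ defines the class $\ess R=[J^{\ess},c]$, where $c\in R$ is arbitrary.

\begin{lem}\label{classes}
$1.$ The classes below $[J,c]$ are the $[I,c']$ with $I\subseteq J$ essential and $c'$ in the $J$-residue of $c$. For two such chambers, $[I,c']=[I,c'']$ if and only if they lie in a residue of type $I\cup(I^\perp\cap J)$.\\
$2.$ For residues $R,R'$, the class $\ess(\proj_RR')$ lies below $\ess R$ and below $\ess R'$.\\
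$3.$ If $R$ is contained in a bounded neighborhood of $R'$, then $\ess R\leq\ess R'$.
\end{lem}

\begin{proof}
If $[I,x]\leq[J,x]=[J,c]$, let $c'$ be the chamber of the $J$-residue of $c$ that lies in the $J^\perp$-residue of $x$. Since $J^\perp\subseteq I^\perp$, we have $[I,x]=[I,c']$. The rest of Assertion 1 follows by intersecting residues. By facts 2 and 3, the residues $\proj_RR'$ and $\proj_{R'}R$ define the same class, which gives Assertion 2. In Assertion 3, $R$ lies in a bounded neighborhood of $\proj_RR'$ by fact 1. The corresponding inclusion of parabolic subgroups has finite index, so $\ess R=\ess(\proj_RR')$ by fact 3.
\end{proof}

By Assertion 1, $\leq$ is a partial order along which the rank increases strictly. Moreover $Q_1\leq Q_2\perp Q_3$ implies $Q_1\perp Q_3$, and the classes below a product are the products of classes below the factors.

For an indefinite class $Q=[J,c]$, put $Q^\perp=[(J^\perp)^{\ind},c]$. This is the largest indefinite class orthogonal to $Q$. We say that $Q$ is \textit{closed} if $Q^{\perp\perp}=Q$.

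\subsection{Kac-Moody groups}

Take a generalized Cartan matrix with connected $2$-spherical diagram $S$, and the split Kac-Moody group it defines over $\mathbb F_q$. Let $\Lambda$ be the subgroup generated by the root groups, modulo its center. It acts on two isomorphic buildings $X_\pm$ of thickness $q+1$; let $G_\pm$ be its closure in $\Aut(X_\pm)$. For $J\subseteq S$, let $H_J\leq G_+$ be the closure of the group generated by the root groups of the subsystem spanned by $J$. It acts properly and strongly transitively on the $J$-residue of the base chamber, and $H_I$ commutes with $H_J$ when $I\subseteq J^\perp$.

\begin{thm}\cite{AM,CR,DJ}\label{KM}
There is $q_0(n)$ such that the following holds for $|S|\leq n$ and $q\geq q_0(n)$.\\
$1.$ All the groups $H_J$ have property (T).\\
$2.$ The group $\Lambda$ is a lattice in $G_+\times G_-$, hence in $\Aut(X_+\times X_-)$.\\
$3.$ If $S$ is indefinite, then $\Lambda$ is infinite, finitely presented, Kazhdan and simple.
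\end{thm}

See also \cite[Theorems 2.6 and 2.7]{LN}. We call a building $X$ \textit{admissible} if it is a finite product of buildings $X_+$, each with $q\geq q_0(|S|)$. The group $\Aut(X)$ is locally compact and second countable. It is unimodular, since its type-preserving subgroup is Weyl transitive.

Conjugating the groups $H_J$ and taking products over the factors, we obtain for each chamber $c$ of an admissible building a family of closed Kazhdan subgroups $H_{J,c}\leq\Aut(X)$. If $I\subseteq J^\perp$, then $H_{I,c}$ and $H_{J,c}$ commute and their product is $H_{I\cup J,c}$. Let $P_R$ denote the stabilizer in $\Aut(X)$ of a residue $R$. If $R$ has type $J$ and contains $c$, then $H_{J,c}$ is cocompact in the open subgroup $P_R$. Both groups are unimodular, so $H_{J,c}$ has finite covolume in $P_R$.

\subsection{Couplings}

Let $G,G'$ be unimodular, locally compact, second countable groups. A \textit{coupling} is a standard measure space $\Omega$ with commuting measure preserving actions of $G$ on the left and $G'$ on the right, such that $\Omega$ is the product of $G$ with a finite measure space as a $G$-space, and likewise for $G'$. Then $G$ preserves a finite measure on $\Omega/G'$. The groups are \textit{measure equivalent} if a coupling exists. This is an equivalence relation, and a group is measure equivalent to its lattices \cite[Appendix A]{BFS}.

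The following theorem is Bader, Furman and Sauer's form of an argument of Furman.

\begin{thm}\cite[Theorems 2.1 and 2.6]{BFS}\label{taut}
Suppose that every coupling $\Omega$ of $G$ with itself admits an almost everywhere unique measurable map $\Phi:\Omega\to G$ with $\Phi(g\om g')=g\Phi(\om)g'$. Then every countable group measure equivalent to $G$ maps onto a lattice of $G$ with finite kernel.
\end{thm}

Identities between measurable maps are meant almost everywhere. We use freely that equivariant maps can be corrected on null sets \cite[Appendix B]{Zi}.

\section{Regular points at infinity}

In this section $Y$ is a building whose diagram is connected and indefinite, and $W$ is its Weyl group. The goal is Corollary \ref{barycenter}.

\subsection{Walls crossed by a regular ray}

We first work in an apartment. Two walls \textit{cross} if the four intersections of the half-spaces they bound are non-empty. A \textit{chain} is a set of half-spaces totally ordered by inclusion. For a set $A$ of half-spaces, $\Pc(A)$ is the smallest parabolic subgroup containing the reflections in their walls.

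\begin{prop}\label{grid}
There is an integer $N$, depending only on $W$, with the following properties.\\
$1.$ \cite{NR} A family of pairwise crossing walls has at most $N$ elements.\\
$2.$ \cite[Lemma 2.8]{CM} Let $A,B$ be finite chains with at least $2N+2$ elements, such that each wall of $A$ crosses each wall of $B$. Let $A'$ be obtained from $A$ by deleting $N$ elements at each end. Then either $\Pc(A)=\Pc(B)$ is affine, or $\Pc(A')$ and $\Pc(B)$ commute.
\end{prop}

A \textit{ray} is an infinite minimal gallery $x_0,x_1,\ldots$. It \textit{enters} one half-space at each step. If it enters $\beta$ before $\beta'$, then either $\beta\supset\beta'$ or their walls cross. The ray is \textit{regular} if none of its tails lies in a proper residue. Put $L=N(2N+1)$.

\begin{lem}\label{separated}
A regular ray enters half-spaces $\alpha_1\supsetneq\alpha_2\supsetneq\cdots$ with the following property: for every $j$, among the walls separating any two given chambers, at most $L$ cross both $\partial\alpha_j$ and $\partial\alpha_{j+1}$.
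\end{lem}

\begin{proof}
By Dilworth's theorem, the half-spaces entered form finitely many chains $C_1,\ldots,C_r$. Monotone sequences of parabolic subgroups are stationary. So, after passing to a tail of the ray, we may assume that each $C_i$ is infinite and that all its tails have the same parabolic closure $P_i$. Each tail then has a finite portion with closure $P_i$. Two nested half-spaces give an infinite dihedral group, so $P_i$ is infinite and irreducible.

We claim that $P_i$ and $P_l$ are equal or commute. Suppose some member of $C_l$ contains no member of $C_i$. The same holds for all later members of $C_l$, so each of them crosses a tail of $C_i$. Choose a long finite portion $B$ of this tail of $C_l$ with $\Pc(B)=P_l$, and then a long, later portion $A$ of $C_i$ with $\Pc(A')=P_i$. Proposition \ref{grid} gives the claim. The same applies with $i$ and $l$ exchanged. In the remaining case, every late member of $C_l$ lies between two members of $C_i$. The walls of these two cut a residue with stabilizer $P_i$, hence so does the wall between them. Thus $P_l\leq P_i$, and equality follows by symmetry.

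By regularity, the reflections in the walls crossed by the ray generate $W$. So $P_1$ is normal in $W$, and $P_1=W$ by fact 3 of Section 2.1.

Choose the $\alpha_j$ in $C_1$ so far apart that the portion $A$ of $C_1$ from $\alpha_j$ to $\alpha_{j+1}$ has at least $2N+2$ elements and satisfies $\Pc(A')=W$. A wall crossing $\partial\alpha_j$ and $\partial\alpha_{j+1}$ crosses every wall of $A$. If more than $L$ such walls separated two chambers, Dilworth's theorem would give a chain $B$ of $2N+2$ of them. This contradicts Proposition \ref{grid}, as $W$ is not affine and has trivial center.
\end{proof}

This is a Coxeter group version of the well-separated hyperplanes of \cite{Ge}.

\subsection{Gromov products and barycenters}

For $u\in Y$ put $b_u(x,y)=d(x,u)-d(y,u)$. The pointwise closure of these functions is a compact metrizable $\Aut(Y)$-space $\Yb$. It is the combinatorial compactification of the set of chambers, studied in \cite{CL}. We write $b_\xi$ for the function given by $\xi\in\Yb$.

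\begin{prop}\label{compactification}
$1.$ \cite[Section 2]{CL} Every $\xi\in\Yb\setminus Y$ is the limit of a ray that starts at any prescribed chamber and lies in an apartment.\\
$2.$ \cite{Le} The action of $\Aut(Y)$ on $\Yb$ is topologically amenable. In particular there are Borel maps $m_n:\Yb\to\Prob(Y)$ such that $\|gm_n(\xi)-m_n(g\xi)\|_1\to0$ for all $g$ and $\xi$.
\end{prop}

A point of $\Yb$ is \textit{singular} if it lies in the closure of a proper residue, and \textit{regular} otherwise. Rays converging to regular points are regular.

Disjoint residues $R,R'$ have disjoint closures. Indeed, let $x\in R$ be closest to $R'$, and let $y$ be the next chamber on a shortest gallery to $R'$. Then $b_u(x,y)$ equals $-1$ for $u\in R$ and $1$ for $u\in R'$. Hence a singular point lies in the closure of only finitely many residues, at most one of each type.

Define the Gromov product of $\xi,\zeta\in\Yb$ at $x\in Y$ by
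\[
(\xi|\zeta)_x=\tfrac12\sup_{y\in Y}\big(b_\xi(x,y)+b_\zeta(x,y)\big)\in[0,\infty].
\]
It is Borel. For a chamber $u$ it equals $(\xi|u)_x=\frac12(d(x,u)+b_\xi(x,u))$, which is continuous in $\xi$. For two chambers it is the usual Gromov product. If $(x_n)$ is a ray from $x$ to $\xi$, then $(x_n|\zeta)_x$ increases to $(\xi|\zeta)_x$. Changing the base chamber gives
\begin{equation}\label{base}
(\xi|\zeta)_z=(\xi|\zeta)_x+d(x,z)-(\xi|z)_x-(\zeta|z)_x.
\end{equation}
We write $\xi\sim\zeta$ if $(\xi|\zeta)_x=\infty$.

\begin{prop}\label{directions}
$1.$ On regular points, $\sim$ is an equivalence relation with countable equivalence classes.\\
$2.$ If $\xi_1,\xi_2,\xi_3$ are regular and pairwise inequivalent, then $z\mapsto\sum_{i<j}(\xi_i|\xi_j)_z$ is a proper function on $Y$.
\end{prop}

\begin{proof}
Let $\xi$ be regular and let $(x_n)$ be a ray from $x=x_0$ to $\xi$ in an apartment $\Sigma$. Take $(\alpha_j)$ as in Lemma \ref{separated}, and let $x_{t_j}$ be the first chamber of the ray in $\alpha_j$. For $v\in\Sigma$ we have two estimates.

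(a) If $v\notin\alpha_j$, then $v$ lies in at most $t_{j+1}+L$ of the half-spaces entered.

(b) If $v\in\alpha_{j+1}$, then $v$ lies in all but at most $L$ of the first $t_j$ half-spaces entered.

Indeed, a half-space entered after $\alpha_{j+1}$ and containing $v\notin\alpha_j$ is contained in neither $\alpha_j$ nor $\alpha_{j+1}$, so its wall crosses both. Likewise, one of the first $t_j$ half-spaces that misses $v\in\alpha_{j+1}$ contains neither of them, so its wall crosses both.

For $z\in\Sigma$, let $\rho_z$ be the retraction onto $\Sigma$ centered at $z$. It preserves distances from $z$ and does not increase distances. Therefore
\begin{equation}\label{retraction}
(u|u')_z\leq(\rho_zu|\rho_zu')_z\qquad(u,u'\in Y),
\end{equation}
and the right hand side is the number of walls separating $z$ from both $\rho_zu$ and $\rho_zu'$.

\textit{Assertion 1.} A half-space entered by the ray that contains no $\alpha_j$ crosses $\partial\alpha_j$ for all large $j$, so there are at most $L$ of these. Start the ray later, so that there is none. We claim that then
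\begin{equation}\label{domination}
b_\zeta(x,\cdot)\geq b_\xi(x,\cdot)\quad\text{for every }\zeta\sim\xi.
\end{equation}
Fix $n$, put $z=x_n$, and choose $\alpha_j$ contained in the first $n$ half-spaces. Since $\zeta\sim\xi$, there is $m>n$ with $(\zeta|x_m)_z>t_{j+1}+L$. The same inequality holds for chambers $u$ close to $\zeta$, so $\rho_zu\in\alpha_j$ by \eqref{retraction} and (a). No wall then separates $z$ from both $x$ and $\rho_zu$, whence $(x|u)_z=0$. Thus $b_\zeta(x,x_n)=n$, and $b_\zeta(x,y)\geq n-d(x_n,y)=b_{x_n}(x,y)$ for all $y$. Letting $n\to\infty$ proves \eqref{domination}.

If $\zeta\sim\xi\sim\zeta'$, then \eqref{domination} gives $(\zeta|\zeta')_x\geq(\xi|\xi)_x=\infty$, so $\sim$ is transitive. If two equivalent regular points satisfy \eqref{domination} with the same chamber $x$, they are equal. So each equivalence class injects into $Y$.

\textit{Assertion 2.} Now $x$ is arbitrary. We show that for every $c$ there is $C$ such that, for $u,u'\in Y$,
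\begin{equation}\label{morse}
(\xi|u)_x>C\ \text{ and }\ (\xi|u')_x\leq c\quad\Longrightarrow\quad(u|u')_x\leq C.
\end{equation}
Choose $j$ with $t_{j-1}>c+L$, and put $z=x_{t_j}$ and $C=t_j+t_{j+2}+L$. We have $(x|u')_z=t_j-(z|u')_x\geq t_j-c$. By \eqref{retraction}, $\rho_zu'$ lies in at most $c$ of the first $t_j$ half-spaces, so $\rho_zu'\notin\alpha_j$ by (b). On the other hand $(\xi|u)_z>t_{j+2}+L$, so $\rho_zu\in\alpha_{j+1}$ by \eqref{retraction} and (a).

Consider a wall separating $z$ from both $\rho_zu$ and $\rho_zu'$, other than the first $t_{j+1}$ walls crossed by the ray. It separates $x_{t_j-1}$ from $\rho_zu'$, both outside $\alpha_j$. It also separates $x_{t_{j+1}}$ from $\rho_zu$, both inside $\alpha_{j+1}$. So it crosses $\partial\alpha_j$ and $\partial\alpha_{j+1}$. Hence $(u|u')_z\leq t_{j+1}+L$, and $(u|u')_x\leq C$. This proves \eqref{morse}.

Apply \eqref{morse} with $\xi=\xi_i$ and $c=(\xi_i|\xi_j)_x$, letting $u'$ run along a ray from $x$ to $\xi_j$. We obtain $C$ such that, for every chamber $z$, at most one of the three numbers $(\xi_i|z)_x$ exceeds $C$. Each is at most $d(x,z)$. By \eqref{base}, $\sum_{i<j}(\xi_i|\xi_j)_z\geq d(x,z)-4C$.
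\end{proof}

We call the equivalence classes of regular points \textit{directions}.

\begin{cor}\label{barycenter}
There is an equivariant Borel map $\nu\mapsto\nu^\flat$ from $\Prob(\Yb)$ to the measures of mass at most $1$ on the set of proper residues of $Y$, such that $\nu^\flat=0$ only if $\nu$ is carried by at most two directions.
\end{cor}

\begin{proof}
To a singular point attach the uniform measure on the proper residues whose closure contains it. To three pairwise inequivalent regular points attach the uniform measure on the chambers minimizing the function of Proposition \ref{directions}. Integrate against $\nu$ and $\nu^{\otimes3}$ respectively, and take half the sum. If the result is zero, Fubini's theorem shows that $\nu$ is carried by one or two directions.
\end{proof}

\section{Supports of parabolic subgroups}

\subsection{Cocycles into an indefinite building}

Let $Y$ be as in Section 3. Let $H$ be a locally compact, second countable group preserving a finite measure on a standard space $Z$, and let $\alpha:H\times Z\to\Aut(Y)$ be a measurable cocycle. A \textit{field} on a countable $\Aut(Y)$-set $E$ is a measurable map $\mu$ from $Z$ to the measures of mass at most $1$ on $E$, with $\mu(hz)=\alpha(h,z)\mu(z)$. Taking square roots, fields give invariant vectors of $L^2(Z,\ell^2E)$. Conversely, non-zero invariant vectors give non-zero fields.

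We say that $\alpha$ is \textit{irreducible} if every field on the proper residues of $Y$ is zero, and \textit{elliptic} if some field on $Y$ is almost everywhere non-zero. To \textit{shrink} $Z$ is to replace it by an $H$-invariant subset of positive measure. This preserves irreducibility.

\begin{lem}\label{kazhdan}
If $H$ is Kazhdan and there is an equivariant map $\nu:Z\to\Prob(\Yb)$, then there is a non-zero field on $Y$.
\end{lem}

\begin{proof}
Put $f_n(z)=(\int m_n\,d\nu(z))^{1/2}$, with $m_n$ as in Proposition \ref{compactification}. These vectors of $L^2(Z,\ell^2Y)$ have constant norm, and $\|hf_n-f_n\|\to0$ for each $h$ by dominated convergence. For positive definite functions, pointwise convergence to a constant is uniform on compact sets. So property (T) gives a non-zero invariant vector.
\end{proof}

A \textit{boundary} of $H$ is a standard probability space $B$ with an amenable non-singular action, such that every equivariant measurable map from $B\times B$ to a separable unitary representation is constant. Boundaries exist \cite{Ka}, and a product of boundaries is a boundary of the product group. Applying the definition to $L^2(Z)$ and $L^2(Z,\ell^2E)$, we see that invariant functions and fields on $B\times B\times Z$ depend only on the coordinate $z$. By amenability there is an equivariant map $\varphi:B\times Z\to\Prob(\Yb)$.

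We will use an elementary remark twice. If a measurable family of probability measures is carried by a fixed countable set, and the total variation distance between two independent members is almost surely constant, then this constant is zero. Indeed, by separability the distance is less than any given $\varepsilon>0$ with positive probability.

\begin{lem}\label{boundarymap}
Suppose that $H$ is Kazhdan and $\alpha$ is irreducible.\\
$1.$ Every equivariant map $\psi:B\times B\times Z\to\Prob(\Yb)$ is almost everywhere carried by at most two directions.\\
$2.$ Almost every $\varphi(b,z)$ is carried by a single direction $[b,z]$, and $[b,z]\neq[b',z]$ for almost every $(b,b',z)$.
\end{lem}

\begin{proof}
The field $\psi^\flat$ depends only on $z$, so it vanishes. This proves Assertion 1.

The distance $\|\varphi(b,z)-\varphi(b',z)\|$ is invariant, hence is a function $D(z)$. If $D$ vanished on a set of positive measure, $\varphi$ would be independent of $b$ there, and Lemma \ref{kazhdan} would contradict irreducibility. By the remark, for almost every $z$ no countable set carries almost all the measures $\varphi(b,z)$.

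Now apply Assertion 1 to $\frac12(\varphi(b,z)+\varphi(b',z))$. If a typical $\varphi(b,z)$ charged two directions, these would carry almost every $\varphi(b',z)$. This is impossible, since directions are countable. For the same reason, the invariant event $[b,z]=[b',z]$ is null.
\end{proof}

\begin{prop}\label{product}
Let $H=H_1\times H_2$ be Kazhdan and $\alpha$ irreducible. After shrinking $Z$, the restriction of $\alpha$ to one factor is elliptic and its restriction to the other is irreducible.
\end{prop}

\begin{proof}
Take $B=B_1\times B_2$. By Lemma \ref{boundarymap}, two of the directions
\[
[(b_1,b_2),z],\qquad[(b_1,b_2'),z],\qquad[(b_1',b_2'),z]
\]
coincide, and the first differs from the last. Which two coincide depends only on $z$. After shrinking $Z$ and possibly exchanging the factors, we may assume that $[(b_1,b_2),z]$ does not depend on $b_2$. The distance between $\varphi(b_1,b_2,z)$ and $\varphi(b_1,b_2',z)$ depends only on $z$, so it is zero by the remark. For almost every $b_1$ we thus get an $H_2$-equivariant map $Z\to\Prob(\Yb)$. By Lemma \ref{kazhdan}, $H_2$ has a non-zero field on $Y$. The largest subset of $Z$ on which $H_2$ is elliptic is $H_1$-invariant, and we shrink $Z$ to it.

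Let $\mu$ be a nowhere zero field on $Y$ for $H_2$, and let $E$ be the set of proper residues. For small $\varepsilon>0$, the formula
\[
u(z)(R)^2=\sum_{y\in Y}\mu(z)(y)\,\varepsilon^{d(y,R)}
\]
defines an everywhere positive $H_2$-invariant vector $u\in L^2(Z,\ell^2E)$. Suppose that $v\geq0$ is a non-zero $H_1$-invariant vector. Since $\langle u,v\rangle>0$, the projection of $v$ on the $H_2$-invariant vectors is non-zero. It is still $H_1$-invariant, which contradicts the irreducibility of $\alpha$.
\end{proof}

\begin{prop}\label{affine}
Let $H$ be a Kazhdan group acting properly and strongly transitively on an irreducible Euclidean building of dimension at least $2$. Then $\alpha$ is not irreducible.
\end{prop}

\begin{proof}
We recall the classical structure of $H$, see \cite{CC,CL,Pa}. It acts strongly transitively on the spherical building at infinity, whose Weyl group $W_0$ is irreducible of rank at least $2$. Let $P$ be the stabilizer of a chamber at infinity, and $M\leq P$ the pointwise stabilizer of an apartment at infinity containing it. The group $P$ is amenable. Put $B=H/P$. The map $gM\mapsto(gP,gw_0P)$, where $w_0$ is the longest element of $W_0$, identifies $H/M$ with the conull set of opposite pairs in $B\times B$.

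There is a regular translation $a\in M$ such that, for $p\in P$, the sequence $a^{-n}pa^n$ is bounded and accumulates only in $M$. So a vector fixed by $M$ in a unitary representation is fixed by $P$. It is also fixed by the opposite subgroup, hence by $H$. Therefore $B$ is a boundary.

Suppose that $\alpha$ is irreducible. Shrink $Z$ so that each of the finitely many events $[gwP,z]=[gw'P,z]$, for $w,w'\in W_0$, is null or conull. The elements $h\in H$ such that $[ghP,z]=[gP,z]$ for almost every $(g,z)$ form a subgroup containing $P$. It corresponds to a standard parabolic subgroup $W_1\leq W_0$. By Lemma \ref{boundarymap}, the directions $[gwP,z]$ take at most two values as $w$ varies. So $W_1$ has index at most $2$, and irreducibility of $W_0$ forces $W_1=W_0$. Then $[gP,z]=[gw_0P,z]$ almost everywhere, contradicting Lemma \ref{boundarymap}.
\end{proof}

\subsection{Supports in a coupling}

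Let $X,X'$ be admissible buildings and $\Omega$ a coupling of $G=\Aut(X)$ with $G'=\Aut(X')$. For a closed subgroup $H\leq G$, an \textit{$H$-field} is a measurable map $\mu$ from $\Omega$ to the measures of mass at most $1$ on the residues of $X'$, with
\[
\mu(h\om g')=g'^{-1}\mu(\om)\qquad(h\in H,\ g'\in G').
\]
Countable convex combinations of $H$-fields are $H$-fields. By exhaustion, some $H$-field charges, at almost every $\om$, all the residues charged by any other. Let $\mathcal R_H(\om)$ be the set of residues it charges. This set contains $X'$. It is stable under $(R,R')\mapsto\proj_RR'$, as one sees by pushing forward the square of the field. By Lemma \ref{classes}, the classes $\ess R$ with $R\in\mathcal R_H(\om)$ have a least element. We call it the \textit{support} $\supp_H(\om)$.

Restricting and normalizing, we obtain an $H$-field $\mu_H$ of probability measures that charges only residues of class $\supp_H(\om)$. Supports increase with $H$, and
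\begin{equation}\label{equivariance}
\supp_{gHg^{-1}}(g\om g')=g'^{-1}\supp_H(\om).
\end{equation}

If $H\leq P$ has finite covolume, then $\supp_H=\supp_P$. Indeed, $\int_{P/H}\mu_H(p^{-1}\om)\,dp$ is a $P$-field. So, for almost every $p$, we have $\supp_P(\om)\leq\supp_H(p^{-1}\om)\leq\supp_P(p^{-1}\om)=\supp_P(\om)$.

Residues of $X$ defining the same class are at finite Hausdorff distance, so their stabilizers are commensurable. For a class $Q=[J,c]$ we may therefore define
\[
\tau_\om(Q)=\supp_{P_R}(\om)=\supp_{H_{J,c}}(\om),\qquad\s_\om(Q)=\tau_\om(Q)^{\ind},
\]
where $R$ is any residue with $\ess R=Q$. Exchanging the two sides of the coupling, we define $\tau'_\om$ and $\s'_\om$ on the classes of $X'$.

\begin{lem}\label{components}
For almost every $\om$, the following holds.\\
$1.$ If $Q_1\perp Q_2$, then $\s_\om Q_1\perp\s_\om Q_2$ and $\s_\om(Q_1\times Q_2)=\s_\om Q_1\times\s_\om Q_2$.\\
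$2.$ If $Q$ is connected and affine, then $\s_\om Q=\emptyset$.
\end{lem}

\begin{proof}
Let $H=H_{J,c}$. Fix a connected indefinite class $Q'$ of $X'$, of type $I$, and let $N\leq G'$ be its stabilizer, an open subgroup. The region $\Pi(Q')$ is a product $Y\times Y^\perp$ with $Y$ of type $I$, and $N$ acts on $Y$.

Let $\Omega'$ be the set of $\om$ such that $Q'$ is a component of $\supp_H(\om)$, and suppose it is not null. It is invariant under $H\times N$. A support has boundedly many components, so $Z=\Omega'/N$ has finite $H$-invariant measure. A section of $\Omega'\to Z$ gives a cocycle $H\times Z\to N$, hence a cocycle $\alpha:H\times Z\to\Aut(Y)$.

Let $K\leq H$ be closed. We compare fields for $\alpha|_K$ with $K$-fields. For $\om\in\Omega'$, a residue charged by $\mu_H(\om)$ has the form $Y\times R_1$. A field for $\alpha|_K$ on residues $R_0$ of $Y$ thus gives measures on the residues $R_0\times R_1$. Summing over the components of $\supp_H(\om)$ in the orbit $G'Q'$, and rescaling, we obtain a $K$-field. This has two consequences.

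(a) The cocycle $\alpha$ is irreducible, by minimality of $\supp_H$.

(b) Where $\alpha|_K$ is elliptic, $\supp_K\perp Q'$.

\noindent In the other direction, projecting $\mu_K$ to $Y$ gives a field for $\alpha|_K$. Lemma \ref{classes} then yields:

(c) Where $\alpha|_K$ is irreducible, $Q'\leq\supp_K$.

Assertion 2 follows from (a) and Proposition \ref{affine}, since an affine $2$-spherical diagram has rank at least $3$.

For Assertion 1, write $Q_i=[J_i,c]$, $H_i=H_{J_i,c}$ and $H=H_1H_2$. Consider the points of $Z$ at which there is no $i$ with $Q'\leq\supp_{H_i}$ and $Q'\perp\supp_{H_{3-i}}$. They form an $H$-invariant set by \eqref{equivariance}. This set is null by Proposition \ref{product}, (b) and (c). There are countably many $Q'$, and $\supp_{H_i}\leq\supp_H$. So the components of $\s_\om(Q_1\times Q_2)$ split into two sets, whose products are $\s_\om Q_1$ and $\s_\om Q_2$.
\end{proof}

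\begin{thm}\label{sigma}
For almost every $\om$, the maps $\s=\s_\om$ and $\s'=\s'_\om$ between the indefinite classes of $X$ and of $X'$ preserve order, orthogonality and products, and satisfy
\[
Q\leq\s'\s Q,\qquad Q'\leq\s\s'Q'.
\]
They restrict to mutually inverse bijections between the closed classes, and these bijections preserve connectedness. Moreover $\s_{g\om g'}=g'^{-1}\s_\om g^{-1}$.
\end{thm}

\begin{proof}
Order is preserved because supports increase with the subgroup. Orthogonality and products are given by Lemma \ref{components}, and equivariance by \eqref{equivariance}.

Let $Q=\ess R$. For each residue $R'$ of $X'$, let $\nu_{R'}$ be a $P_{R'}$-field of probability measures on the residues of $X$ of class $\tau'_\om(\ess R')$. Choose these so that $\nu_{g'R'}(\om)=\nu_{R'}(\om g')$. Put
\[
\lambda(\om)=\sum_{R'}\mu_{P_R}(\om)(R')\;\nu_{R'}(\om).
\]
Then $\lambda(h\om g')=h\lambda(\om)$ for $h\in P_R$ and $g'\in G'$. Integrating over $\Omega/G'$, we get a finite $P_R$-invariant measure on the residues of $X$. Hence, for almost every $\om$, any residue $R''$ charged by $\lambda(\om)$ has a finite $P_R$-orbit. As $P_R$ is transitive on $R$, this puts $R$ in a bounded neighborhood of $R''$. By Lemma \ref{classes},
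\[
Q\leq\ess R''=\tau'_\om\tau_\om Q.
\]
If $Q$ is indefinite, it follows that $Q\leq\s'(\tau_\om Q)$. By Lemma \ref{components}, the affine components of $\tau_\om Q$ do not contribute to the right hand side, so $Q\leq\s'\s Q$. The other inequality is symmetric.

Now let $Q$ be closed. Since $\s'\s Q\perp\s'\s(Q^\perp)\geq Q^\perp$, we have $\s'\s Q\leq Q^{\perp\perp}=Q$, so $\s'\s Q=Q$. The class $Q'=(\s Q)^{\perp\perp}$ is orthogonal to $\s(Q^\perp)$. So $\s'Q'\perp Q^\perp$, which gives $\s'Q'\leq Q$ and $Q'\leq\s\s'Q'\leq\s Q$. Thus $\s Q$ is closed.

Finally, $\emptyset$ is the only class orthogonal to itself, so $\s$ and $\s'$ fix it. By the two inequalities, they send non-empty classes to non-empty classes. If $\s Q$ is a product of two non-empty classes, then so is $Q=\s'\s Q$.
\end{proof}

\section{Reconstruction of generic buildings}

Let $X,X'$ be admissible buildings, of types $S,S'$, all of whose irreducible factors are generic. We fix maps $\s,\s'$ as in Theorem \ref{sigma} and show that they come from an isomorphism $X\to X'$. The arguments of Sections 5.1 and 5.2 are purely combinatorial, and they also apply with $X$ and $X'$ exchanged.

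\subsection{Invariance of the rank}

\begin{lem}\label{diagram}
$1.$ Let $T\subseteq S$ with $|T|\leq36$, and $u\in S\setminus T$. There is a connected indefinite $K\subseteq T^\perp$ with $|K|=4$ and $u\notin K\cup K^\perp$.\\
$2.$ Every indefinite class of rank at most $36$ is closed.\\
$3.$ Every connected indefinite $J\subseteq S$ contains a connected indefinite subset with at most $10$ elements.
\end{lem}

\begin{proof}
In the component of $u$, choose successively four generators that commute with $T$, but not with $u$ or with each other. Their diagram properly contains a cycle, so it is indefinite. This proves Assertion 1. It shows that each $u\notin T$ lies outside $((T^\perp)^{\ind})^\perp$, which gives Assertion 2.

A connected $9$-spherical diagram is spherical or affine \cite[Proposition 5.2]{LN}. So $J$ has a connected non-spherical subset with at most $9$ elements. If this subset is affine, add an adjacent vertex of $J$.
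\end{proof}

From now on, all classes considered are connected and indefinite. Between two such classes $Q_1<Q_2$ there is a chain containing every intermediate rank, obtained by adding adjacent vertices one at a time.

\begin{lem}\label{shift}
$1.$ If $\rk Q\leq21$, then $\rk\s Q\leq\rk Q+7$.\\
$2.$ For each component $S_0$ of $S$, the difference $\rk\s Q-\rk Q$ takes a single value $e(S_0)$ on the classes of rank at most $21$ with type in $S_0$.
\end{lem}

\begin{proof}
Let $r=\rk Q$. If $\rk\s Q\geq r+8$, then by Lemma \ref{diagram} there is a chain of closed classes below $\s Q$ with ranks $10,\ldots,r+8$. Its image under $\s'$ is a chain of $r-1$ distinct classes with ranks between $3$ and $r$, which is absurd.

Suppose that $Q_1<Q_2$ have consecutive ranks, at most $21$. All classes below $\s Q_2$ are closed, so none lies strictly between $\s Q_1$ and $\s Q_2$. Hence these two classes also have consecutive ranks. It remains to see that any two classes in Assertion 2 are joined by such steps. At a fixed chamber, we can descend from any type to a type of size at most $10$. Two of these lie in a connected type of size at most $21$, because $S_0$ is generic. To pass to an $s$-adjacent chamber with $s\in S_0$, use a type containing $s$. Adjacencies of type $s\notin S_0$ do not change the classes.
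\end{proof}

Call $J\subseteq S$ \textit{robust} if it stays connected and indefinite after removing at most two elements. Any subset $I$ of a component, with $|I|\leq8$, lies in a robust set of size at most $14$: add six generators that commute neither with each other nor with any element of $I$.

\begin{lem}\label{robust}
Let $J$ be robust with $|J|\leq14$, and $c\in X$. Write $\s[J,c]=[J',x]$ and let $R'$ be the $J'$-residue of $x$. There are an injection $\theta:J\to J'$ and pairwise intersecting residues $R_s\subseteq R'$ of type $J'\setminus\{\theta s\}$, for $s\in J$, such that $\ess R_s=\s[J\setminus\{s\},c]$.
\end{lem}

\begin{proof}
Put $Q=[J,c]$, $Q_s=[J\setminus\{s\},c]$ and $Q_{st}=[J\setminus\{s,t\},c]$. By Lemma \ref{shift}, the type of $\s Q_s$ is $J'\setminus\{\theta s\}$ for some $\theta s\in J'$. As $J'$ is connected, $\theta s$ does not commute with this type. By Lemma \ref{classes}, $\s Q_s$ is defined by a unique residue $R_s\subseteq R'$ of that type.

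Let $s\neq t$. Neither $s$ nor $t$ commutes with $J\setminus\{s,t\}$, so $Q_s$ and $Q_t$ are the only classes strictly between $Q_{st}$ and $Q$. Hence $\s Q_s$ and $\s Q_t$ are the only classes strictly between $\s Q_{st}$ and $\s Q$. Write $\s Q_{st}=[J'',y]$, with $y\in R'$ and $J''=J'\setminus\{u,v\}$.

Suppose that $u$ commutes with $J''$. Then $J''\cup\{v\}$ is connected, since $J'$ is. As $y'$ runs over the $u$-panel of $y$, the classes $[J''\cup\{v\},y']$ are distinct and lie strictly between $\s Q_{st}$ and $\s Q$. There are at least three of them by thickness, a contradiction. So neither $u$ nor $v$ commutes with $J''$, and the two intermediate classes are $[J''\cup\{u\},y]$ and $[J''\cup\{v\},y]$. Thus $\theta s\neq\theta t$ and $y\in R_s\cap R_t$.
\end{proof}

\begin{cor}\label{rank}
The map $\s$ preserves the rank of classes of rank at most $21$.
\end{cor}

\begin{proof}
The injection $\theta$ shows that $e(S_0)\geq0$. The type $J'$ has at most $21$ elements and lies in a component $S_0'$. Since $\s'\s Q=Q$, the constant of $\s'$ on $S_0'$ is $-e(S_0)$. It is non-negative by symmetry.
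\end{proof}

\subsection{Chambers and panels}

Let $\cI$ be the set of connected indefinite subsets of $S$ with four elements, and put $\cO(c)=\{[I,c]:I\in\cI\}$. For $T\subseteq S$ let $\cI_T=\{I\in\cI:T\subseteq I\cup I^\perp\}$. We use primes for the same objects in $X'$. By Lemma \ref{diagram},
\begin{equation}\label{types}
\text{if }|T|\leq2,\text{ then }\ \cI_T\subseteq\cI_{\{u\}}\iff u\in T.
\end{equation}
If $T$ is the type of the smallest residue containing $c_1$ and $c_2$, then
\begin{equation}\label{intersection}
\cO(c_1)\cap\cO(c_2)=\{[I,c_1]:I\in\cI_T\}.
\end{equation}
In particular $\cO(c)$ determines $c$.

\begin{prop}\label{reconstruction}
There is a unique isomorphism $f:X\to X'$ such that $\s\cO(c)=\cO'(f(c))$ for all $c\in X$.
\end{prop}

\begin{proof}
Fix $c$. We first show that the regions of the classes in $\s\cO(c)$ pairwise intersect. Let $I_1,I_2\in\cI$. If they lie in different components, then $\s[I_1,c]\perp\s[I_2,c]$, and the regions meet by definition.

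Otherwise choose a robust $J\supsetneq I_1\cup I_2$ with $|J|\leq14$, and apply Lemma \ref{robust}. By the Helly property, the residues $R_s$ have a common chamber $y$. By Corollary \ref{rank}, $\theta$ is a bijection. Let $I$ be $I_1$ or $I_2$. For $s\in J\setminus I$ we have $\s[I,c]\leq\ess R_s$, so the region of $\s[I,c]$ meets $R_s$ and its type avoids $\theta s$. This type has four elements, so it is $\theta(I)$. By the Helly property again, the region meets $\bigcap_{s\in J\setminus I}R_s$, which is the $\theta(I)$-residue of $y$. Hence it contains $y$, for both choices of $I$.

A third use of the Helly property gives a chamber $f(c)$ with $\s\cO(c)\subseteq\cO'(f(c))$. Since $\s$ is injective on $\cO(c)$, we get $|\cI|\leq|\cI'|$, and equality holds by symmetry. So $\s\cO(c)=\cO'(f(c))$. This determines $f(c)$, and the map $f$ is a bijection, whose inverse comes from $\s'$. Let $\Theta_c:\cI\to\cI'$ be the bijection given by $\s[I,c]=[\Theta_cI,f(c)]$.

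By \eqref{types} and \eqref{intersection}, a chamber $c_1\neq c$ is adjacent to $c$ exactly when $\cO(c)\cap\cO(c_1)$ is maximal among such intersections. Two neighbors lie in the same panel of $c$ exactly when they give the same intersection. So $f$ and $f^{-1}$ map panels to panels. At each $c$ we obtain a bijection $\theta_c:S\to S'$, with $\Theta_c(\cI_{\{s\}})=\cI'_{\{\theta_cs\}}$.

Let $c_1$ be $s$-adjacent to $c$. Then $\theta_{c_1}s=\theta_cs$, and $\Theta_{c_1}$ agrees with $\Theta_c$ on $\cI_{\{s\}}$. For $t\neq s$, we deduce
\[
\cI'_{\{\theta_cs,\,\theta_ct\}}=\Theta_c(\cI_{\{s,t\}})=\Theta_{c_1}(\cI_{\{s,t\}})=\cI'_{\{\theta_cs,\,\theta_{c_1}t\}}.
\]
By \eqref{types}, $\theta_{c_1}t=\theta_ct$. Thus $\theta_c$ does not depend on $c$. So $f$ is an isomorphism of chamber systems, hence of buildings.
\end{proof}

\subsection{Application to Kac-Moody lattices}

Both theorems of the introduction follow from the next one, which also covers complete Kac-Moody groups.

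\begin{thm}\label{couplings}
Let $X,X'$ be admissible buildings with generic irreducible factors, and $\Omega$ a coupling of $\Aut(X)$ with $\Aut(X')$. There is an almost everywhere unique measurable map $\Phi$ from $\Omega$ to the space of isomorphisms $X'\to X$ such that $\Phi(g\om g')=g\Phi(\om)g'$. In particular, $X$ and $X'$ are isomorphic.
\end{thm}

\begin{proof}
Let $f_\om$ be the isomorphism associated with $\s_\om$ by Proposition \ref{reconstruction}. Each chamber $f_\om(c)$ is determined by finitely many values of $\s_\om$, so $f_\om$ is measurable in $\om$. Uniqueness of $f_\om$ and equivariance of $\s_\om$ give $f_{g\om g'}=g'^{-1}f_\om g^{-1}$. Put $\Phi(\om)=f_\om^{-1}$.

Conversely, let $\Phi$ be any equivariant map. For each residue $R$, the Dirac mass at $\Phi(\om)^{-1}R$ is a $P_R$-field. So $\s_\om Q\leq\Phi(\om)^{-1}Q$ for indefinite $Q$, and likewise $\s'_\om Q'\leq\Phi(\om)Q'$. Then $Q\leq\s'_\om\s_\om Q\leq\Phi(\om)\s_\om Q$, whence $\s_\om Q=\Phi(\om)^{-1}Q$. Therefore $\Phi(\om)^{-1}=f_\om$.
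\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
Let $X=X_+\times X_-$. By Theorem \ref{KM}, $\Lambda$ is a lattice in $\Aut(X)$. So $\Gamma$ is measure equivalent to $\Lambda$ if and only if it is measure equivalent to $\Aut(X)$. This holds if $\Gamma$ is a lattice in $\Aut(X)$ modulo a finite kernel. The converse is Theorem \ref{taut}, whose hypothesis is Theorem \ref{couplings} with $X'=X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
If the lattices are measure equivalent, so are $\Aut(X_+\times X_-)$ and $\Aut(X'_+\times X'_-)$. By Theorem \ref{couplings} the two products are isomorphic, hence so are their irreducible factors. Conversely, if the buildings are isomorphic, the two groups are lattices in the same locally compact group. Finally, a building determines its thickness and its Coxeter diagram, and a simply laced diagram determines the generalized Cartan matrix.
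\end{proof}

\section{Examples and comparison with $\ell^2$-Betti numbers}

Choose a $2$-spherical generalized Cartan matrix of rank $n$ uniformly at random, either among all of them or among the simply laced ones. Each pair of generators commutes with a fixed probability in $(0,1)$, independently of the other pairs. There are $O(n^{40})$ pairs $(I,I')$ in Definition \ref{generic}, and each fails the condition with exponentially small probability. So the matrix is generic with probability tending to $1$.

For an explicit family, let $p\equiv1\pmod4$ be a prime. Take $S=\mathbb F_p$, and join two vertices by a simple edge when their difference is a square. This Paley graph is generic for all large $p$ \cite{BT}. By Theorem \ref{classification}, the associated lattices over fields with $q\geq q_0(p)$ are pairwise not measure equivalent as $(p,q)$ varies.

\begin{cor}\label{betti}
For each $n$ and each large enough prime power $q$, there are $2^{(1/2-o(1))n^2}$ finitely presented, Kazhdan, simple Kac-Moody lattices of rank $n$ over $\mathbb F_q$ that are pairwise not measure equivalent and have proportional sequences of $\ell^2$-Betti numbers. Here $o(1)$ tends to $0$ as $n\to\infty$.
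\end{cor}

\begin{proof}
Almost all simply laced diagrams of rank $n$ are generic and contain no $3\log_2n$ pairwise commuting generators. These diagrams form $2^{(1/2-o(1))n^2}$ isomorphism classes. Their spherical subsets are forests, so they have at most $m=\lceil6\log_2n\rceil$ elements, and there are at most $n^{m+1}$ of them.

For large $q$, the formula of Dymara and Januszkiewicz \cite[Section 8]{DJ} reads
\[
\beta^k(G_+)=\sum_{J\subseteq T}\frac{(-1)^{|T\setminus J|}\,\dim\widetilde H^{k-1}(K_J;\mathbb C)}{W_T(q)}.
\]
Here $T$ ranges over spherical subsets, $W_T$ is the growth polynomial, and $K_J$ is the simplicial complex of spherical subsets of $S\setminus J$. The sum vanishes for $k>m$. Group its terms by the isomorphism type of $T$. By the usual bound on partitions, there are $e^{O(\sqrt m)}$ such types. Hence the whole sequence is determined by $n^{o(1)}$ integers of absolute value at most $n^{3m+3}$, and at most $e^{n^{o(1)}}$ sequences occur.

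By the K\"unneth formula and the proportionality theorem for lattices \cite[6.5 and 5.9]{Pe}, the sequence of $G_+$ determines that of $\Lambda$ up to a factor. The pigeonhole principle and Theorem \ref{classification} conclude the proof.
\end{proof}

\begin{rem}
Theorem \ref{sigma} shows that, for all $2$-spherical diagrams and large fields, the ordered set of closed classes with its orthogonality relation is a measure equivalence invariant. If no two indefinite subdiagrams of $S$ commute, this set only records the decomposition $X_+\times X_-$. A classification for such diagrams therefore requires a different argument.
\end{rem}

\end{document}
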